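\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\la{\langle}\def\ra{\rangle}\def\bs{\backslash}
\def\fa{\mathfrak a}\def\fA{\mathfrak A}\def\cc{\mathbf c}
\def\cH{\mathcal H}\def\cE{\mathcal E}\def\cP{\mathcal P}
\def\eps{\varepsilon}

\begin{document}

\title{The Eisenstein spectrum of loop groups at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the orthogonal complement of the cuspidal functions in the spherical $L^2$-space of an arithmetic quotient of a loop group over $\Q$, at the critical level. The Laplacian has discrete spectrum there. Its eigenfunctions correspond to families of automorphic forms on the maximal Levi subgroups with matching constant terms, and are Eisenstein series induced from the truncations of these forms. For the loop group of $SL_2$, the spectrum consists of two copies of the cuspidal spectrum of $SL_2(\Z)$ and the zeros of two explicit combinations of Riemann zeta functions.
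\end{abstract}

\maketitle

\section{Introduction}

For a reductive group, Langlands \cite{La} decomposed the orthogonal complement of the cusp forms in $L^2$ by means of Eisenstein series and their residues. His theorem reduces this part of the spectrum to automorphic forms on Levi subgroups, and it underlies the trace formula.

Much of the theory of Eisenstein series has been carried over to loop groups. Garland constructed the arithmetic quotients \cite{G80}, proved the convergence of Borel Eisenstein series \cite{G04,G06}, and established Maass--Selberg relations \cite{GMS}. In the last work he also obtained a measure on the quotient when the loop rotation is large (see \cite[\S1.1]{DP}). Other global fields are treated in \cite{BK,Li}, and examples of cusp forms are given in \cite{LZ}. Series induced from cusp forms on the underlying finite-dimensional group turn out to be entire \cite{BK,GMP}, and there is a similar theorem for a class of indefinite Kac--Moody groups \cite{CLL}.

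To our knowledge, no counterpart of Langlands' decomposition accompanies these results, and the lack of spectral methods is singled out in \cite[\S1.1]{GMP} as a basic obstacle. The problem is thus: \emph{What is the non-cuspidal $L^2$-spectrum of a loop group?} Once the loop rotation is fixed, the problem makes sense at the critical level. This is the level at which the Casimir operator does not differentiate in the direction of the rotation (cf.\ \cite{EFK}).

We solve it for spherical functions of full level, for every untwisted type and every positive value of the rotation.

Let $G$ be the centrally extended real loop group of a simple Chevalley group, with simple roots $\alpha_i$, $i\in I=\{0,\dots,\ell\}$, arithmetic subgroup $\Gamma$, unitary form $K$ and degree derivation $D$. Fix $\tau>0$ and put $X=Ge^{\tau D}/K$. In Section~\ref{sec-lap} we define a Hilbert space $\cH$ of $\Gamma$-invariant functions of critical level on $X$, and a self-adjoint Laplacian $\Delta$ on it. Let $\cE\subset\cH$ be the orthogonal complement of the functions whose constant terms along all proper parabolic subgroups vanish.

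Let $P^i$ be the maximal parabolic subgroup obtained by deleting the node $i$, and put $\Gamma^i=\Gamma\cap P^i$. A constant term along $P^i$ is a function on a finite-dimensional arithmetic locally symmetric space $X^i$. A \emph{matching family} of eigenvalue $\lambda$ is a tuple $(\varphi^i)_{i\in I}$ of automorphic forms on the $X^i$ such that $\Delta\varphi^i=\lambda\varphi^i$, and such that $\varphi^i$ and $\varphi^k$ have the same constant term along $P^i\cap P^k$ for all $i,k$. Any point $T$ of the closed alcove of size $\tau$ gives an Arthur truncation operator $\Lambda^T$ on each $X^i$; see \eqref{trunc}.

Our main result is the following.

\begin{theorem}\label{main}
The space $\cE$ is the Hilbert direct sum of finite-dimensional eigenspaces $\cE_\lambda$ of $\Delta$. For every $\lambda\in\C$, taking constant terms is an isomorphism from $\cE_\lambda$ onto the space of matching families of eigenvalue $\lambda$. The inverse is given by the absolutely convergent series
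\begin{equation}\label{series}
\varphi(x)=\sum_{i\in I}\ \sum_{\gamma\in\Gamma^i\bs\Gamma}(\Lambda^T\varphi^i)(\gamma x),
\end{equation}
and $\|\varphi\|^2=\sum_{i\in I}\int_{X^i}\Lambda^T\varphi^i\cdot\overline{\varphi^i}$.
\end{theorem}

Thus the continuous spectra of the Levi subgroups are replaced by a discrete set, cut out by the matching condition. In rank one the answer is completely explicit. Put $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, and consider the even entire functions
\begin{align*}
Z_+(s)&=(s^2-1)\big(\xi(1+s)e^{\tau s/4}+\xi(1-s)e^{-\tau s/4}\big),\\
Z_-(s)&=s(s^2-1)\big(\xi(1+s)e^{\tau s/4}-\xi(1-s)e^{-\tau s/4}\big).
\end{align*}

\begin{theorem}\label{sl2}
For the loop group of $SL_2$, the eigenvalues of $\Delta$ on $\cE$, with multiplicity, are the numbers $-s^2/2$, where $\pm s$ runs over
\begin{enumerate}
\item the parameters of a basis of Maass cusp forms for $SL_2(\Z)$, with hyperbolic eigenvalues $(1-s^2)/4$, each taken twice, and
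\item the distinct zeros of $Z_+Z_-$, each pair $\pm s$ taken once.
\end{enumerate}
\end{theorem}

The critical level lies outside the Godement range, so the convergence of \eqref{series} has to come from the decay of $\Lambda^T\varphi^i$. For this we use the method of \cite{GMP}, in which exponential decay and an inequality between Iwasawa components give a comparison with a convergent Borel Eisenstein series. The main point is then to compute the constant terms of \eqref{series}. We rewrite its partial sums as alternating sums over finite subcomplexes of the building, and adapt a cancellation argument of Arthur \cite[Lemma 1.1]{A2}. Truncation on loop groups goes back to \cite{GMS}, and similar sums over buildings occur for $p$-adic groups in \cite{MS,BKV}.

In Section~\ref{sec-ex} we show that, for Borel data in any rank, the matching condition is a system of Bethe equations with scattering matrix $\xi(s)/\xi(s+1)$. We construct a solution for every regular dominant weight, and we prove Theorem~\ref{sl2}. In higher rank we do not list the matching families with intermediate cuspidal support or with non-generic parameters, and it would be interesting to do so.

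\section{Loop groups and Borel Eisenstein series}

We fix notation, collect standard facts, and derive the estimates on $\Gamma$-orbits that we need. General references are \cite{G80}, \cite[\S2]{GMP} and \cite{Kac,Ku}. The letters $C$ and $\eps$ denote positive constants that may change from line to line.

\subsection{Loop groups}
Let $\mathfrak g$ be a split simple real Lie algebra of rank $\ell$, with Cartan subalgebra $\fa$, Weyl group $W$, coroot lattice $Q^\vee$ and highest root $\vartheta$. Normalize the invariant form by $(\vartheta,\vartheta)=2$. The affine algebra $\mathfrak g((z))\oplus\R\cc\oplus\R D$ has simple roots $\alpha_i$, $i\in I$, where $\alpha_0=\delta-\vartheta$ and $\delta(D)=1$. Its simple coroots form a basis of $\fa\oplus\R\cc$, and $\cc=\sum n_i\alpha_i^\vee$ with $n_i>0$. Let $\varpi_i$ be the fundamental weights, with $\varpi_i(D)=0$. Put $\rho=\sum\varpi_i$ and $h^\vee=\rho(\cc)$.

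Let $G$ be the corresponding complete simply connected Kac--Moody group over $\R$. Let $B$ be its Borel subgroup and $U$ the pro-unipotent radical of $B$. The Iwasawa decomposition identifies
\[
X=Ge^{\tau D}/K\ \cong\ U\times\fA,\qquad \fA=\tau D+\fa+\R\cc,
\]
by $ue^HK\leftrightarrow(u,H)$. We write $H(x)$ for the second coordinate of $x$, $\bar H$ for the component of $H$ in $\fa$, and $|H|$ for the norm of $\bar H$. We fix $T\in\fA$ with $\alpha_i(T)\ge0$ for all $i\in I$.

The group $\Gamma$ is generated by $\Gamma_U=\Gamma\cap U=U(\Z)$ and by the copies of $SL_2(\Z)$ attached to the simple roots. The index of $\Gamma_U$ in $\Gamma\cap B$ is finite. Let $U_n\subset U$ be the normal subgroup belonging to the roots of height at least $n$. Then $\Gamma_U\bs U$ is the projective limit of the compact nilmanifolds $\Gamma_UU_n\bs U$, and has an invariant probability measure $du$. Every conjugate of $U_n$ by an element of $\Gamma$ contains some $U_{n'}$. A function on $X$ is called \emph{smooth} if it is locally pulled back from a smooth function on some $(U/U_n)\times\fA$.

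For $J\subsetneq I$, let $P_J$ be the standard parabolic subgroup and $N_J$ its pro-unipotent radical. Let $L_J$ be the finite-dimensional Chevalley group with root system $\Phi_J$ spanned by the $\alpha_j$, $j\in J$. The group $\Gamma_J=\Gamma\cap P_J$ is generated by $\Gamma\cap B$ and $L_J(\Z)$, and $P_J(\Q)=L_J(\Z)B(\Q)$. The space
\[
S_J=N_J\bs X/e^{\R\cc}\cong(U/N_J)\times\fa
\]
is the product of the symmetric space of $L_J$ and a flat factor of dimension $\ell-|J|$. A superscript $i$ stands for the subscript $I\setminus\{i\}$, and $X^i=\Gamma^i\bs S^i$. For $w$ in the affine Weyl group,
\begin{equation}\label{image}
(wN^iw^{-1}\cap P_J)N_J\ \text{ is generated by $N_J$ and the root groups of }\ \{\beta\in\Phi_J:\la w\varpi_i,\beta^\vee\ra>0\}.
\end{equation}

Finally, the module of highest weight $\varpi_i$ has a $K$-invariant inner product with orthogonal weight spaces. It also has a $\Gamma$-stable lattice, graded by weights, on which the inner product is integral. The lattice contains a highest weight vector $v_i$ of norm one, and $P^i$ is the stabilizer of $\R v_i$. Note that $\|x^{-1}v_i\|=e^{-\varpi_i(H(x))}$ for $x\in X$.

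\subsection{Borel Eisenstein series}
Parts (3) and (4) of the next lemma are Garland's reduction theory, and (2) is a form of the inequality between the central and classical directions in \cite{GMP}.

\begin{lemma}\label{heights}
Let $x\in X$, $\gamma\in\Gamma$ and $i\in I$.
\begin{enumerate}
\item If $\gamma\in BwP^i$, then $\varpi_i(H(x))\le(w\varpi_i)(H(\gamma x))$.
\item We have $\varpi_i(H(\gamma x))\ge\varpi_i(H(x))-C(1+|H(\gamma x)|^2)$, with $C$ independent of $x$ and $\gamma$.
\item Let $R>0$. As $y$ varies in a small neighborhood of $x$, the inequality $\varpi_i(H(\gamma y))>-R$ holds for only finitely many cosets $\Gamma^i\gamma$, and $|H(\gamma y)|\le R$ for only finitely many cosets $\Gamma_U\gamma$.
\item There is $R_0$ such that every $\Gamma$-orbit meets the set $\{|H|\le R_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lowest component of $\gamma v_i$ has weight $w\varpi_i$. It has norm at least one and is unchanged by $U$. Hence $\|x^{-1}v_i\|=\|(\gamma x)^{-1}\gamma v_i\|\ge e^{-(w\varpi_i)(H(\gamma x))}$, which is (1).

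Every $w\varpi_i$ is the translate of some $\mu\in W\varpi_i$ by some $q\in Q^\vee$. By \cite[\S6.5]{Kac},
\begin{equation}\label{quad}
(w\varpi_i)(H)=\mu(H)+n_i(q,\bar H)-\tau\big(\la\mu,q\ra+\tfrac12n_i(q,q)\big),\qquad H\in\fA.
\end{equation}
As $\tau>0$, this is at most $\varpi_i(H)+C(1+|H|^2)$. So (1) implies (2).

Suppose that $\varpi_i(H(\gamma y))>-R$ and $\gamma^{-1}\in BwP^i$. Then $(w\varpi_i)(H(y))>-R$ by (1), and \eqref{quad} leaves finitely many choices of $w\varpi_i$. Thus $\gamma^{-1}v_i$ lies in a fixed finite-dimensional $B$-stable graded subspace. It is a lattice vector with $\|y^{-1}\gamma^{-1}v_i\|<e^R$, so there are finitely many choices for it, and hence for $\Gamma^i\gamma$. The second assertion of (3) follows from the first, from (2) and from $\bigcap_i\Gamma^i=\Gamma\cap B$.

By (3), $\rho(H)$ attains a maximum on each orbit. At such a point, reduction theory for $SL_2(\Z)$ gives $e^{\alpha_i(H)}\ge\sqrt3/2$ for all $i$. Since $\delta(H)=\tau$, this bounds $|H|$.
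\end{proof}

The following is the case of spectral parameter $2\rho$ in Garland's theorem on uniform convergence in the Godement range.

\begin{theorem}[\cite{G06}]\label{garland}
For every compact $\Omega\subset\fA$, the series $\sum_{\gamma\in\Gamma_U\bs\Gamma}e^{3\rho(H(\gamma x))}$ is bounded on $U\times\Omega$.
\end{theorem}

\begin{corollary}\label{count}
Let $\Omega\subset\fA$ be compact and $\eps>0$. For $x\in U\times\Omega$ and $R>0$,
\[
\#\{\gamma\in\Gamma_U\bs\Gamma:|H(\gamma x)|\le R\}\le Ce^{CR^2},\qquad
\sum_{\gamma\in\Gamma_U\bs\Gamma}e^{\rho(H(\gamma x))}\exp\big(-e^{\eps|H(\gamma x)|}\big)\le C.
\]
\end{corollary}

\begin{proof}
Lemma~\ref{heights}(2) gives $\rho(H(\gamma x))\ge-C(1+|H(\gamma x)|^2)$. The first bound follows from this and Theorem~\ref{garland}. So does the second, because $\exp(-e^{\eps|H(\gamma x)|})\le Ce^{2\rho(H(\gamma x))}$.
\end{proof}

\section{The Laplacian at the critical level}\label{sec-lap}

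\subsection{Definition of the Hilbert space}
A function $\varphi$ on $X$ is \emph{critical} if $\varphi(e^{r\cc}x)=e^{h^\vee r}\varphi(x)$ for $r\in\R$. Equivalently,
\[
\varphi^\flat=e^{-\rho(H)}\varphi
\]
depends only on $(u,\bar H)$. Put $M=(\Gamma_U\bs U)\times\fa$, with the measure $du\,d\bar H$.

Choose root vectors $E_a$, of roots $\beta_a$, that form an orthonormal basis of $\operatorname{Lie}U$ for the form $-\frac12(E,\theta E')$, where $\theta$ is the Chevalley involution. View them as left-invariant vector fields on $U$. With $\nabla_\fa^2$ the Euclidean Laplacian in $\bar H$, define
\[
\mathcal L=-\nabla_\fa^2-\sum_ae^{2\beta_a(H)}E_a^2,\qquad(\Delta\varphi)^\flat=\mathcal L\varphi^\flat .
\]
The sum is locally finite on smooth functions. Up to sign and an additive constant, $\Delta$ is the Casimir operator in Iwasawa coordinates. On $N^i$-invariant functions it is the positive Laplacian of $S^i$, shifted by the squared length of the Weyl vector of $L^i$.

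\begin{lemma}\label{inv}
The operator $\Delta$ commutes with $\Gamma$. Moreover, let $b\ge0$ be a Borel function on $M$, and let $a\ge0$ be a $\Gamma_U$-invariant Borel function on $X$ with $a(e^{r\cc}x)=e^{2h^\vee r}a(x)$. Then
\begin{equation}\label{sym}
\int_Me^{-2\rho(H(x))}\,b(x)\sum_{\gamma\in\Gamma_U\bs\Gamma}a(\gamma x)=\int_Me^{-2\rho(H(x))}\,a(x)\sum_{\gamma\in\Gamma_U\bs\Gamma}b(\gamma x).
\end{equation}
\end{lemma}

\begin{proof}
Fix $i$. Write $x=\nu g$ with $\nu\in N_{\{i\}}$, $g=u_{\alpha_i}(t)e^H$ and $H=\frac12(\log y)\alpha_i^\vee+H'$, where $\alpha_i(H')=0$. An element $\gamma$ of the $i$-th copy of $SL_2(\Z)$ conjugates $\nu$, acts on $t+\sqrt{-1}\,y$ by a M\"obius transformation, and fixes $H'$. In these coordinates $\Delta$ is the sum of an operator in $H'$ and
\[
-(\alpha_i,\alpha_i)\big(y^2(\partial_t^2+\partial_y^2)+\tfrac14\big)-\sum_{\beta_a\ne\alpha_i}(\operatorname{Ad}(g)E_a)^2,
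\]
where the last sum acts on $\nu$. This sum is unchanged when $g$ is multiplied on the right by $SO(2)$, which acts orthogonally on $\operatorname{Lie}N_{\{i\}}$. Hence $\Delta$ commutes with $\gamma$. It clearly commutes with $\Gamma_U$, and therefore with $\Gamma$.

Next consider subgroups $\Theta\subset\Gamma_U$ that contain some $\Gamma\cap U_n$. The space $\Theta\bs X/e^{\R\cc}$ is a covering of $M$. Let $\int_\Theta a$ be the integral of $e^{-2\rho(H)}a$ for the lifted measure. We claim that
\[
\int_\Theta a(\gamma\,\cdot)=\int_{\gamma\Theta\gamma^{-1}}a
\]
for all $\gamma\Theta\gamma^{-1}$-invariant $a$ of the same homogeneity, whenever $\gamma\in\Gamma$ and both groups are of this kind. The claim is a local identity of measures, so its truth does not depend on $\Theta$. By taking $\Theta$ small, we see that it suffices to check it on generators of $\Gamma$. It is clear for $\gamma\in\Gamma_U$. For $\gamma$ in the $i$-th copy of $SL_2(\Z)$, take $\Theta=\Gamma\cap N_{\{i\}}$. The measure is then the product of the invariant probability measure in $\nu$, of $y^{-2}dt\,dy$, and of a measure in $H'$. Each factor is preserved by $\gamma$.

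Now split the left side of \eqref{sym} according to the double cosets $\Gamma_U\gamma\Gamma_U$, unfold, and apply the claim with $\Theta=\Gamma_U\cap\gamma^{-1}\Gamma_U\gamma$. The result is the contribution of $\Gamma_U\gamma^{-1}\Gamma_U$ to the right side.
\end{proof}

Take $\chi_0\ge0$ in $C_c^\infty(\fa)$, positive on $\{|H|\le R_0\}$, and put $\chi=\chi_0\cdot(\sum_{\Gamma_U\bs\Gamma}\chi_0(\gamma\,\cdot)^2)^{-1/2}$. By Lemma~\ref{heights}, $\chi\in C_c^\infty(M)$ and $\sum_{\Gamma_U\bs\Gamma}\chi(\gamma x)^2=1$. Let $\cH$ be the space of $\Gamma$-invariant critical Borel functions of finite norm, modulo null functions, for
\[
\la\varphi,\psi\ra=\int_M\chi^2\,\varphi^\flat\,\overline{\psi^\flat}.
\]
By \eqref{sym}, this does not depend on $\chi$. For a function $f$ on $M$, put
\[
\cP f(x)=\sum_{\gamma\in\Gamma_U\bs\Gamma}e^{\rho(H(\gamma x))}f(\gamma x).
\]
If $\psi\in\cH$ and $\cP|f|\in\cH$, then \eqref{sym} and Corollary~\ref{count} give
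\begin{equation}\label{unfold}
\la\cP f,\psi\ra=\int_Mf\,\overline{\psi^\flat},\qquad\int_{M\cap\{|H|\le R\}}|\psi^\flat|^2\le Ce^{CR^2}\|\psi\|^2.
\end{equation}
A smooth $\varphi\in\cH$ equals $\cP(\chi^2\varphi^\flat)$. So the smooth elements of $\cH$ form the subspace $\mathcal D=\cP C_c^\infty(M)$, which is dense by \eqref{unfold}.

The constant term of $\psi\in\cH$ along $P_J$ is
\[
\psi_J(x)=\int_{(\Gamma\cap N_J)\bs N_J}\psi(\nu x)\,d\nu,
\]
and $\psi$ is \emph{cuspidal} if all $\psi^i$ vanish almost everywhere. Let $\cE^0$ be the span of the $\cP f$ with $f\in C_c^\infty(M)$ invariant under some $N^i$. By \eqref{unfold}, its closure is the space $\cE$ of the introduction.

We normalize the invariant measure on $X^i$ as follows. Choose an $N^i$-invariant function $b^i\ge0$ on $M$ with $\sum_{\Gamma_U\bs\Gamma^i}b^i(\gamma x)=1$, and put $\int_{X^i}\varphi\overline\psi=\int_Mb^i\varphi^\flat\overline{\psi^\flat}$.

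\subsection{Self-adjointness}
The use of the wave equation below follows Chernoff \cite{Ch}.

\begin{proposition}\label{sa}
The operator $\Delta$ is essentially self-adjoint on $\mathcal D$. It is bounded below and has compact resolvent. The subspace $\cE$ reduces $\Delta$, and $\cE^0$ is a core for $\Delta$ on $\cE$.
\end{proposition}

\begin{proof}
We have $\Delta\cP=\cP\mathcal L$, so $\Delta$ is symmetric by \eqref{unfold}. Let $\mathcal Q(f)=\int_M|\nabla f|^2$ be the Dirichlet form of $\mathcal L$. For $\varphi\in\mathcal D$, integration by parts gives
\[
\la\Delta\varphi,\varphi\ra=\mathcal Q(\chi\varphi^\flat)-\int_M|\nabla\chi|^2|\varphi^\flat|^2\ge\mathcal Q(\chi\varphi^\flat)-C\|\varphi\|^2.
\]
So $\Delta$ is bounded below. For the moment, let $\Delta$ denote its Friedrichs extension.

Let $\Pi_n$ be averaging over $U_n$ on $L^2(M)$. It commutes with $\mathcal L$. The function $f_n=(\Pi_{n+1}-\Pi_n)f$ has mean zero along the torus $(\Gamma\cap U_n)U_{n+1}\bs U_n$. These tori have bounded dimension and diameter, and a root of height $n$ is at least $\eps n-C$ on the support of $\chi$. Hence $\mathcal Q(f_n)\ge\eps e^{\eps n}\|f_n\|^2$ for $f=\chi\varphi^\flat$, and therefore
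\[
\|f-\Pi_nf\|^2\le Ce^{-\eps n}\mathcal Q(f).
\]
Rellich's theorem applies to $\Pi_nf$, and $\varphi\mapsto\chi\varphi^\flat$ is an isometry. So the form domain embeds compactly in $\cH$, and the resolvent is compact.

Any $f\in C_c^\infty(M)$ lives on a finite-dimensional quotient of $M$, where $\mathcal L$ is a weighted Laplacian of a complete metric. By finite propagation speed, $f_t=\cos(t\sqrt{\mathcal L})f$ lies in $C_c^\infty(M)$. It is $N^i$-invariant if $f$ is. Pairing with eigenfunctions of $\Delta$ shows that $\cP f_t=\cos(t\sqrt\Delta)\cP f$. Thus $\cE$ is stable under all $\cos(t\sqrt\Delta)$, and so it reduces $\Delta$.

Finally, suppose that $\psi\in\cE$ is orthogonal to $(\Delta+R^2)\cE^0$. For $N^i$-invariant $f$ we get $\la\cP f_t,\psi\ra=\la\cP f,\psi\ra\cosh Rt$. But $\|\cP f_t\|\le e^{C|t|}\|\cP f\|$. If $R>C$, this forces $\psi=0$. Hence $\cE^0$ is a core on $\cE$. The same argument shows that $\mathcal D$ is a core on $\cH$.
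\end{proof}

\section{Decomposition of the Eisenstein spectrum}

This section contains the proof of Theorem~\ref{main}. It is convenient to begin with a growth condition weaker than moderate growth.

\begin{definition}
An \emph{admissible family} of eigenvalue $\lambda\in\C$ consists of smooth critical $\Gamma_JN_J$-invariant functions $\varphi_J$ on $X$, for $J\subsetneq I$, such that
\begin{enumerate}
\item $\Delta\varphi_J=\lambda\varphi_J$;
\item for $J\subset J'$, the constant term of $\varphi_{J'}$ along $P_J$ is $\varphi_J$;
\item $|\varphi_J^\flat(x)|\le Ce^{C|H(x)|^2}$ on $X$.
\end{enumerate}
\end{definition}

A matching family, together with its constant terms, is admissible.

The space $S_J$ is the solvable Lie group $(U/N_J)\rtimes\exp\fa$, and $\mathcal L$ induces a left-invariant elliptic operator on it. By analytic elliptic regularity, there is a compact neighborhood $\omega$ of the identity such that every solution of $\mathcal Lf=\lambda f$ on $S_J$ satisfies
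\begin{equation}\label{analytic}
|(Y^mf)(y)|\le C^{m+1}m!\,|Y|^m\,\|f(y\,\cdot)\|_{L^2(\omega)}\qquad(y\in S_J,\ Y\in\operatorname{Lie}S_J,\ m\ge0).
\end{equation}

\begin{lemma}\label{ct}
The constant terms of an eigenfunction $\varphi\in\cH$ form an admissible family.
\end{lemma}

\begin{proof}
Applying \eqref{unfold} to $N_J$-invariant $f$ shows that $\varphi_J^\flat$ is a weak, hence smooth, eigenfunction on $S_J$. Condition (2) is clear. For $y=(u,H)$, the map from $y\omega$ to $\Gamma_U\bs S_J$ has multiplicity at most $Ce^{C|H|}$, and the left Haar measure on $y\omega$ is at most $Ce^{C|H|}du\,d\bar H$. So (3) follows from \eqref{analytic} with $m=0$ and the bound in \eqref{unfold}.
\end{proof}

Fix an admissible family. The next lemma is a variant of the exponential decay of cusp forms, due to Bernstein; see \cite{KO} and \cite[Appendix]{GMP}.

\begin{lemma}\label{decay}
Let $J'=J\sqcup\{k\}\subsetneq I$ and $C_0>0$. On the set of $y=(u,H)$ with $\alpha_j(H)\ge-C_0$ for all $j\in J'$,
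\[
|\varphi_{J'}^\flat(y)-\varphi_J^\flat(y)|\le C\exp\big(C|H|^2-\eps e^{\alpha_k(H)}\big).
\]
\end{lemma}

\begin{proof}
List the positive roots $\beta_1,\dots,\beta_r$ in $\Phi_{J'}\setminus\Phi_J$ by decreasing height. The first $s$ root groups generate a normal subgroup $V_s$ of $U/N_{J'}$. Let $f_s$ be the average of $\varphi_{J'}^\flat$ over $V_s(\Z)\bs V_s$, so that $f_0=\varphi_{J'}^\flat$ and $f_r=\varphi_J^\flat$. Every $f_s$ is a $\Gamma_U$-invariant eigenfunction satisfying the bound (3).

The function $g(t)=f_{s-1}(u_{\beta_s}(t)y)$ has period one and mean $f_s(y)$. We may take $u$ in a fixed compact set. Then $u_{\beta_s}(t)y=y\exp(tY)$ in $S_{J'}$ with $|Y|\le Ce^{-\alpha_k(H)}$, since each of the listed roots is at least $\alpha_k(H)-C$ at $H$. By \eqref{analytic}, for $m\ge1$,
\[
|f_{s-1}(y)-f_s(y)|\le\sup|g^{(m)}|\le Ce^{C|H|^2}\big(Cm\,e^{-\alpha_k(H)}\big)^m.
\]
Take $m=\lfloor e^{\alpha_k(H)-1}/C\rfloor$ and sum over $s$. If this $m$ is zero, the lemma follows from (3).
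\end{proof}

We now use the building of $G$ over $\Q$. A \emph{simplex} is a coset $\sigma=\Gamma_J\gamma$ with $J\subsetneq I$. It has dimension $\ell-|J|$. Its faces are the $\Gamma_{J'}\gamma$ with $J\subset J'\subsetneq I$, and its vertices are the $\Gamma^k\gamma$ with $k\notin J$. Put
\[
P_\sigma=\gamma^{-1}P_J\gamma,\qquad N_\sigma=\gamma^{-1}N_J\gamma,\qquad\varphi_\sigma(x)=\varphi_J(\gamma x).
\]
The \emph{height} at $x$ of a vertex $v=\Gamma^k\gamma$ is $t_v(x)=\varpi_k(H(\gamma x)-T)/n_k$. The \emph{lowest} vertex of a simplex is the one of least height, with ties broken in favor of the smallest $k$.

For $i\notin J$, let $\widehat{\mathbf 1}^{\,i}_J(x)$ be $1$ if $\Gamma^i$ is the lowest vertex of $\Gamma_J$ at $x$, and $0$ otherwise. Define
\begin{equation}\label{trunc}
\Lambda^T\varphi^i(x)=\sum_{J\subset I\setminus\{i\}}(-1)^{\ell-|J|}\sum_{\gamma\in\Gamma_J\bs\Gamma^i}\widehat{\mathbf 1}^{\,i}_J(\gamma x)\,\varphi_J(\gamma x).
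\end{equation}
The sum is finite by Lemma~\ref{heights}(3), and it is a critical $\Gamma^iN^i$-invariant function. The fundamental weights of $L^i$ are the $\varpi_k-(n_k/n_i)\varpi_i$, $k\ne i$. So, off the null set where ties occur, \eqref{trunc} is Arthur's truncation \cite{A2}.

\begin{lemma}\label{conv}
For every compact $\Omega\subset\fA$, the series $\sum_{\gamma\in\Gamma^i\bs\Gamma}|\Lambda^T\varphi^i(\gamma x)|$ is bounded on $U\times\Omega$.
\end{lemma}

\begin{proof}
We follow the proof of \cite[Lemma 1.4]{A2}. Arthur's partition \cite[Lemma 6.4]{A1}, applied to $L^i$ with a fixed sufficiently regular point $T'$, says that for every $J\subset I\setminus\{i\}$,
\[
\sum_{J_1\subset J}\ \sum_{\gamma\in\Gamma_{J_1}\bs\Gamma_J}F_{J_1}(\gamma x)\,\mathbf 1_{J_1}^J(\gamma x)=1.
\]
Here $F_{J_1}$ is the indicator function of a $\Gamma_{J_1}$-invariant set, each point of which has a $\Gamma_{J_1}$-translate with
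\begin{equation}\label{bdd}
|\alpha_j(H)|\le C\qquad(j\in J_1).
\end{equation}
The function $\mathbf 1_{J_1}^J$ is the indicator of the following condition: for all $k\in J\setminus J_1$, the component of $\alpha_k$ orthogonal to $\Phi_{J_1}$ is positive on $H-T'$. Inserting the partition in \eqref{trunc} gives
\[
\Lambda^T\varphi^i(x)=\sum_{J_1}\sum_{\gamma\in\Gamma_{J_1}\bs\Gamma^i}(F_{J_1}\Psi_{J_1})(\gamma x),\qquad
\Psi_{J_1}=\sum_{J_1\subset J\subset I\setminus\{i\}}(-1)^{\ell-|J|}\,\mathbf 1_{J_1}^J\,\widehat{\mathbf 1}^{\,i}_J\,\varphi_J.
\]
By Corollary~\ref{count}, it is enough to prove that
\begin{equation}\label{psi}
|\Psi_{J_1}^\flat(y)|\le C\exp\big(-e^{\eps|H|}\big)
\end{equation}
at all points $y=(u,H)$ satisfying \eqref{bdd}. We may assume that $|H|$ is large.

Put $E=I\setminus(J_1\cup\{i\})$. Let $A\subset E$ be the set of $k$ for which the positivity condition above holds at $y$. Let $A'\subset E$ be the set of $k$ for which $\Gamma^i$ is lower than $\Gamma^k$ at $y$. The sets $J$ that contribute to $\Psi_{J_1}(y)$ are those with $E\setminus A'\subset J\setminus J_1\subset A$. We may therefore assume that $A\cup A'=E$.

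Write $H-T\equiv\sum_{k\ne i}b_k\alpha_k^\vee$ modulo $\R\cc$. Then $b_k\ge0$ on $A'$ and $b_k\le0$ on $E\setminus A'$. By \eqref{bdd}, $\alpha_k(H)\ge-C$ on $A$ and $\alpha_k(H)\le C$ on $E\setminus A$. Hence, in the identity
\[
|H-T|^2=\sum_{k\ne i}\frac{2}{(\alpha_k,\alpha_k)}\,b_k\,\alpha_k(H-T),
\]
every term with $k\notin A\cap A'$ is at most $C|H|$. So there is $k\in A\cap A'$ with $\alpha_k(H)\ge\eps|H|$. The contributing sets come in pairs $J$ and $J\sqcup\{k\}$, with opposite signs, and all are contained in $J_1\cup A$. Lemma~\ref{decay} applies to each pair and gives \eqref{psi}.
\end{proof}

Thus \eqref{series} converges absolutely for every admissible family. Its sum $\varphi$ is critical and $\Gamma$-invariant, and $\varphi^\flat$ is bounded on compact subsets of $M$. In particular $\varphi\in\cH$.

\begin{lemma}\label{glue}
The constant term of $\varphi$ along $P^i$ is the given function $\varphi^i$.
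\end{lemma}

\begin{proof}
For $R>0$, let $\Sigma_R(x)$ be the set of simplices all of whose vertices have height greater than $-R$ at $x$. It is finite, locally uniformly in $x$. Grouping the simplices by their lowest vertex, we get
\[
F_R(x):=\sum_{\sigma\in\Sigma_R(x)}(-1)^{\dim\sigma}\varphi_\sigma(x)=\sum_{v=\Gamma^k\gamma\,:\ t_v(x)>-R}\Lambda^T\varphi^k(\gamma x).
\]
Put $N=N^i$, and let $o$ be the vertex $\Gamma^i$. By Lemma~\ref{conv}, $F_R\to\varphi$ boundedly on $Nx$. So it suffices to show that
\begin{equation}\label{goal}
\int_{(\Gamma\cap N)\bs N}F_R(\nu x)\,d\nu=\varphi^i(x)\qquad\text{if }t_o(x)>-R.
\end{equation}

\emph{Step 1: projection toward $o$.} Let $\sigma=\Gamma_{J'}\gamma$. Since $P_{J'}(\Q)=L_{J'}(\Z)B(\Q)$, we can choose $\gamma$ in a cell $BwP^i$ for which $\mu=w\varpi_i$ satisfies $\la\mu,\alpha_j^\vee\ra\ge0$ for all $j\in J'$ (cf.\ \cite[\S4]{CLL}). Put $J=\{j\in J':\la\mu,\alpha_j^\vee\ra=0\}$ and $\sigma^*=\Gamma_J\gamma$. As $B$ normalizes $P_{J'}$, $N_{J'}$ and $N_J$, \eqref{image} gives
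\begin{equation}\label{star}
N_{\sigma^*}=(N\cap P_\sigma)N_\sigma .
\end{equation}
A simplex is determined by its radical. Hence $\sigma^*$ does not depend on the choice of $\gamma$, and $\sigma\mapsto\sigma^*$ commutes with the action of $\Gamma\cap N$.

\emph{Step 2: replacing $\varphi_\sigma$ by $\varphi_{\sigma^*}$.} Only finitely many $(\Gamma\cap N)$-orbits of simplices contribute to \eqref{goal}. The contribution of the orbit of $\sigma$ unfolds to an integral over $(\Gamma\cap V)\bs N$, where $V=N\cap P_\sigma$. This is an integral on a finite-dimensional quotient, because $N\cap N_\sigma$ contains some $U_n$.

Integrate first over $(\Gamma\cap V)\bs V$. Since $V\subset N_{\sigma^*}$, the heights of the vertices of $\sigma$ and the function $\varphi_{\sigma^*}$ are $V$-invariant. By \eqref{star} and admissibility, the average of $\varphi_\sigma$ is $\varphi_{\sigma^*}$. So the integral in \eqref{goal} is unchanged when $F_R(y)$ is replaced by
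\[
\sum_{\sigma\in\Sigma_R(y)}(-1)^{\dim\sigma}\varphi_{\sigma^*}(y)=\sum_\eta e_\eta(y)\,\varphi_\eta(y),\qquad
e_\eta(y)=\sum_{\sigma\in\Sigma_R(y),\ \sigma^*=\eta}(-1)^{\dim\sigma}.
\]
Now $t_o$ and $\varphi_o=\varphi^i$ are $N$-invariant, and $e_o(y)=1$ when $t_o(y)>-R$. It remains to prove that $e_\eta(y)=0$ for such $y$ and all $\eta\ne o$.

\emph{Step 3: cancellation.} We may assume that $\eta$ is of the form $\sigma^*$. Write $\eta=\Gamma_J\gamma$ with $\gamma$ and $\mu$ as in Step~1. Partition $I=I_+\sqcup I_0\sqcup I_-$ according to the sign of $\la\mu,\alpha_k^\vee\ra$, so that $J\subset I_0$. If $J\cup I_+=I$, then $\mu$ is dominant, so $\mu=\varpi_i$ and $\eta=o$. Hence $J\cup I_+\ne I$.

By \eqref{image} and \eqref{star}, the simplices that project to $\eta$ are exactly the $\Gamma_{J'}\gamma$ with $J\subset J'\subset J\cup I_+$. Each of them has the vertices $\Gamma^k\gamma$ with $k\notin J\cup I_+$, together with an arbitrary subset of those with $k\in I_+$.

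Put $T_R=T-R\cc$, and write $H(\gamma y)-T_R=\sum_ks_k\alpha_k^\vee$. The vertex $\Gamma^k\gamma$ has height greater than $-R$ at $y$ if and only if $s_k>0$. So the alternating sum $e_\eta(y)$ vanishes unless $s_k>0$ on $I_-$ and $s_k\le0$ on $I_+$. In that case
\[
\mu(H(\gamma y)-T_R)=\sum_ks_k\la\mu,\alpha_k^\vee\ra\le0 .
\]
But $\mu(H(\gamma y))\ge\varpi_i(H(y))$ by Lemma~\ref{heights}(1), and $\mu(T_R)\le\varpi_i(T_R)$ because $T_R$ is dominant. Therefore $\varpi_i(H(y)-T_R)\le0$, contrary to $t_o(y)>-R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is contained in Proposition~\ref{sa}. By Lemma~\ref{ct}, taking constant terms maps $\cE_\lambda$ to the space $\mathcal A_\lambda$ of admissible families. The map is injective, since $\cE$ contains no nonzero cuspidal function.

Conversely, take a family in $\mathcal A_\lambda$ and let $\varphi$ be the sum of \eqref{series}. Then $\varphi=\sum_i\cP\big(b^i(\Lambda^T\varphi^i)^\flat\big)$. By Lemma~\ref{conv} we may apply \eqref{unfold}, and we obtain
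\begin{equation}\label{inner}
\la\varphi,\psi\ra=\sum_{i\in I}\int_{X^i}\Lambda^T\varphi^i\cdot\overline{\psi^i}\qquad(\psi\in\cH).
\end{equation}
In particular $\varphi\in\cE$. By Lemma~\ref{glue}, $\varphi$ has the prescribed constant terms, so \eqref{inner} also gives the formula for $\|\varphi\|^2$. For $N^i$-invariant $f\in C_c^\infty(M)$,
\[
\la\varphi,\Delta\cP f\ra=\int_M(\varphi^i)^\flat\,\overline{\mathcal Lf}=\lambda\int_M(\varphi^i)^\flat\,\overline f=\lambda\la\varphi,\cP f\ra .
\]
Since $\cE^0$ is a core, $\varphi\in\cE_\lambda$. Thus $\cE_\lambda\cong\mathcal A_\lambda$, and $\mathcal A_\lambda$ is finite-dimensional.

It remains to show that the members of an admissible family are automorphic forms. The Weyl group of each $L_J$ acts linearly on $\fa$ through $W$. By the Harish-Chandra isomorphism, each $p\in\operatorname{Sym}(\fa)^W$ therefore defines an invariant differential operator on every $S_J$, which acts on $U$-invariant functions by $\varphi^\flat\mapsto p(\partial)\varphi^\flat$. These operators are compatible with constant terms, and they preserve the growth condition by \eqref{analytic}. So they act on $\mathcal A_\lambda$. As $\operatorname{Sym}(\fa)$ is finite over $\operatorname{Sym}(\fa)^W$, each $\varphi_J$ is finite under all invariant differential operators of the symmetric space $S_J$.

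In particular $\varphi_J$ is an exponential polynomial along the flat factor. So moderate growth need only be checked on a Siegel set of $L_J$, with the flat variable bounded. For $J=\emptyset$ there is nothing more to check. Otherwise choose, at each point, $k\in J$ with $\alpha_k(H)$ maximal. Then $\alpha_k(H)\ge\eps|H|-C$, and $\varphi_J^\flat-\varphi_{J\setminus\{k\}}^\flat$ is bounded by Lemma~\ref{decay}. Induction on $|J|$ completes the proof.
\end{proof}

\section{Explicit matching families}\label{sec-ex}

We now describe the families that come from cusp forms on maximal Levi subgroups and from the Borel subgroup. Then we treat $SL_2$ completely.

A cusp form on one $X^i$, together with zero on the others, is a matching family if it is an eigenfunction. It is unchanged by truncation. Theorem~\ref{main} and \eqref{inner} therefore give the following interpretation of the cuspidal Eisenstein series at the critical level.

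\begin{corollary}
The maps $f\mapsto\sum_{\Gamma^i\bs\Gamma}f(\gamma\,\cdot)$, defined on cusp forms, extend to an isometric embedding $\bigoplus_{i\in I}L^2_{\mathrm{cusp}}(X^i)\to\cE$ that commutes with $\Delta$.
\end{corollary}

Put $c(s)=\xi(s)/\xi(s+1)$, so that $c(s)c(-s)=1$. From now on, $\alpha>0$ runs over the positive roots of $\mathfrak g$. Call $\nu\in\fa_\C^*$ \emph{generic} if its stabilizer in $W$ is trivial and all $c(\la\nu,\alpha^\vee\ra)$ are finite and nonzero. The equations below have the shape of the Bethe equations of the Bose gas on an alcove \cite{EOS}, and the proof of (2) is the variational argument of Yang and Yang \cite{YY}.

\begin{proposition}\label{bethe}\hfill
\begin{enumerate}
\item Let $\nu$ be generic. There is an eigenfunction $\varphi\in\cE$ for which $\varphi_\emptyset^\flat$ is a nonzero linear combination of the $e^{\eta(\bar H)}$, $\eta\in W\nu$, if and only if
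\begin{equation}\label{bae}
e^{\tau\la\nu,q\ra}=\prod_{\alpha>0}c(\la\nu,\alpha^\vee\ra)^{\la\alpha,q\ra}\qquad\text{for all }q\in Q^\vee.
\end{equation}
Its eigenvalue is $-(\nu,\nu)$. In particular, $(\nu,\nu)$ is real for every generic solution.
\item Each regular dominant integral weight of $\mathfrak g$ gives a generic purely imaginary solution of \eqref{bae}, and distinct weights give distinct $W$-orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $\varphi_\emptyset^\flat=\sum_{\eta\in W\nu}a(\eta)e^{\eta(\bar H)}$. We use the Maass--Selberg relation for $SL_2(\Z)$. It says that if an automorphic form has constant term $y^{1/2}(ay^{s/2}+a'y^{-s/2})$, with $s\ne0$ and $c(s)$ finite, then $a'=c(s)a$.

Decompose $\varphi_{\{j\}}$ by its exponents along the flat factor. The only elements of $W\nu$ with the same restriction to that factor as $\eta$ are $\eta$ and its reflection. The wall $\alpha_0=0$ passes through $\bar H=\tau\vartheta^\vee/2$. We thus get
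\begin{equation}\label{refl}
a(s_j\eta)=c(\la\eta,\alpha_j^\vee\ra)\,a(\eta)\quad(j\ne0),\qquad
a(s_\vartheta\eta)=e^{\tau\la\eta,\vartheta^\vee\ra}\,c(\la\eta,\vartheta^\vee\ra)^{-1}a(\eta).
\end{equation}
The relations with $j\ne0$ have a one-dimensional space of solutions, and these satisfy
\[
a(w\eta)=a(\eta)\prod_{\alpha>0,\ w\alpha<0}c(\la\eta,\alpha^\vee\ra).
\]
For $\alpha>0$ other than $\vartheta$, the number $\la\alpha,\vartheta^\vee\ra$ is $1$ if $s_\vartheta\alpha<0$ and $0$ otherwise. So the last relation in \eqref{refl} is \eqref{bae} for the pair $(\eta,\vartheta^\vee)$. The right side of \eqref{bae} does not depend on the choice of positive roots, and $W\vartheta^\vee$ generates $Q^\vee$. Hence \eqref{refl} has a nonzero solution exactly when \eqref{bae} holds.

Conversely, let $a\ne0$ solve \eqref{refl}. Let $E_J(\eta)$ be the finite-dimensional Eisenstein series obtained by summing $e^{\rho(H)+\eta(\bar H)}$ over $(\Gamma\cap B)\bs\Gamma_J$ and continuing in $\eta$. It is regular at each $\eta\in W\nu$, because its constant term is \cite[IV.1.9]{MW}. Put $\varphi_J=\sum a(\eta)E_J(\eta)$, where $\eta$ runs over representatives for the orbits of the Weyl group of $L_J$ on $W\nu$.

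By the Gindikin--Karpelevich formula and \eqref{refl}, every $\varphi_J$ has constant term $\varphi_\emptyset$ along $B$. An automorphic form with cuspidal support on the Borel subgroup is determined by that constant term \cite[I.3.7]{MW}. So the $\varphi^i$ match, and Theorem~\ref{main} supplies $\varphi$.

(2) For real $r$, write $c(\sqrt{-1}\,r)=-e^{-\sqrt{-1}\,\phi(r)}$ with $\phi$ continuous and odd. If $\Xi(s)=s(s-1)\xi(s)$, then
\[
\phi(r)=2\arg\Xi(1+\sqrt{-1}\,r)-2\arctan r.
\]
The first term increases, by the Hadamard product, so $\phi(r)\ge-\pi$ for $r\ge0$. Since $\sum_{\alpha>0}\la\alpha,q\ra$ is even, $\nu=\sqrt{-1}\,p$ solves \eqref{bae} if and only if
\[
Y(p)=\tau p+\sum_{\alpha>0}\phi(\la p,\alpha^\vee\ra)\,\alpha
\]
is $2\pi$ times an integral weight. The map $Y$ is $W$-equivariant. It is the gradient of
\[
\frac\tau2(p,p)+\sum_{\alpha>0}\frac{(\alpha,\alpha)}2\int_0^{\la p,\alpha^\vee\ra}\phi(r)\,dr\ \ge\ \frac\tau2|p|^2-C|p|,
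\]
so it is surjective. For a regular dominant integral weight $m$, choose $p$ with $Y(p)=2\pi m$. By equivariance, $p$ has trivial stabilizer and $Wp$ determines $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sl2}]
Here $X^0$ and $X^1$ are both the modular surface. Their cusp coordinates $y=e^{\alpha_1(H)}$ and $e^{\alpha_0(H)}$ have product $e^\tau$. The hyperbolic eigenvalue $(1-s^2)/4$ corresponds to $\lambda=-s^2/2$.

The completed Eisenstein series, multiplied by $s^2-1$, is entire and even in $s$. Its constant term is $y^{1/2}C_s(y)$, where
\[
C_s(y)=(s^2-1)\big(\xi(1+s)y^{s/2}+\xi(1-s)y^{-s/2}\big).
\]
The function $C_s$ is never identically zero. For $\operatorname{Re}s\ge0$ and $s\ne0,1$, this is because $\xi(1+s)\ne0$. For $s=0,1$, it follows from the poles of $\xi$. By Green's formula, two automorphic forms with the same eigenvalue have proportional constant terms. Hence the automorphic forms of eigenvalue $\lambda$ are the direct sum of the cusp forms and the line spanned by this series.

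A matching family therefore consists of two arbitrary cusp forms of eigenvalue $\lambda$ and of scalars $a_0,a_1$ with
\[
a_0\,C_s(y)=a_1\,C_s(e^\tau/y).
\]
There is a nonzero solution exactly when $C_s$ is odd or even under $y\mapsto e^\tau/y$, and the solutions then form a line. Since $(y\partial_y)^2C_s=\frac{s^2}4C_s$, the two cases occur exactly when $C_s$ or its derivative vanishes at $y=e^{\tau/2}$. These are the equations $Z_+(s)=0$ and $Z_-(s)=0$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{remark}
It follows that the zeros of $Z_\pm$ are real or purely imaginary. Results of this kind are known; see \cite{He,LS}. The zeros of $Z_+$ also occur in the spectrum of the pseudo-Laplacian of Lax--Phillips and Colin de Verdi\`ere \cite{CdV}, which is defined by cutting off the constant term at height $e^{\tau/2}$. Theorem~\ref{sl2} realizes them as eigenvalues of a Casimir operator, with no boundary condition.
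\end{remark}

\end{document}
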